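\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\str}{str}
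\DeclareMathOperator{\rec}{rec}

\title[Symmetric powers over CM fields]{Symmetric power functoriality for elliptic curves with integral $j$-invariant over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a CM field and let $E/F$ be an elliptic curve without complex multiplication and with integral $j$-invariant. We prove that every symmetric power of $E$ is automorphic over $F$, provided that the mod $2$ representation of $E$ is surjective over $F(\zeta_{2^\infty})$. No relation between $E$ and its complex conjugate is assumed. The proof uses a localised Chern character to patch complexes of unbounded rank, and a 2--3 switch on the Shimura curves of discriminants $6$ and $15$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\textbf{Context.} Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_2(\bA_F)$ which is not automorphically induced. Langlands's conjectures predict that each symmetric power of $\pi$ is a cuspidal automorphic representation. Over a general number field this is known up to the fourth power \cite{KS02,Kim03}. Over totally real fields, Thorne \cite{Tho} used level-raising congruences to go further, and Newton and Thorne obtained all the symmetric powers \cite{NT21a,NT21b,NT26}.

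These methods live on unitary groups. If $F$ is an imaginary CM field, they apply only when $\pi$ is polarizable, that is, conjugate self-dual up to twist. The typical Bianchi modular form is not polarizable, and neither is the typical elliptic curve over $F$. Much is now known about the modularity of such curves \cite{AKT,CN,OAI}. Their symmetric powers are known to become automorphic over some finite extension of $F$, over which one has no control \cite{ACC,BCGNT}. As far as we know, there has been no non-polarizable example for which all the symmetric powers are proved to be automorphic over $F$ itself. In this paper we obtain this for almost all elliptic curves with integral $j$-invariant, over every CM field.

\textbf{Results.} Let $F$ be a CM field. We say that a continuous representation $\rho:G_F\to\GL_2(\overline{\bQ}_p)$ is \emph{of Barsotti--Tate type} if it is unramified almost everywhere, it is potentially crystalline at each $v\mid p$ with all labelled Hodge--Tate weights equal to $\{0,1\}$, and the Zariski closure of its image contains $\SL_2$. We call it \emph{pure} if its Weil--Deligne representation at each finite place is pure of weight $1$. Our main tool is the following version, without self-duality, of the functoriality lifting theorem of \cite{NT21b}.

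\begin{introthm}\label{thm_lift}
Let $p$ be any prime, let $n\geq2$, and let $\rho,\rho':G_F\to\GL_2(\overline{\bQ}_p)$ be of Barsotti--Tate type, with $\rho'$ pure. Assume the following.
\begin{enumerate}
\item We have $\rb\cong\rb'$. The restriction of $\rb$ to $G_{F(\zeta_{p^\infty})}$ is irreducible, and its projective image $H$ satisfies $H^1(H,\ad\rb)=0$.
\item At each $v\mid p$, $\rho$ is potentially ordinary if and only if $\rho'$ is. At each $v\nmid p$, $\rho$ is potentially unramified if and only if $\rho'$ is.
\item $\Sym^{n-1}\rho'$ is automorphic.
\end{enumerate}
Then $\Sym^{n-1}\rho$ is automorphic.
\end{introthm}

The group $H^1(H,\ad\rb)$ vanishes if $p\nmid|H|$. It also vanishes if $p=2$ and $H\cong S_3$, since $\ad\rb$ is then a projective module.

We follow the plan of \cite{NT21b}. After allowing ramification at a set $Q$ of Taylor--Wiles places and passing to a limit, $\rho$ and $\rho'$ lie in one irreducible family. Its image under $\Sym^{n-1}$ lies on a single component $Z$ of a patched pseudodeformation space, because that space is smooth at $\Sym^{n-1}\rho'$. The smoothness rests on the recent local-global compatibility theorems of A'Campo, Hevesi, Thorne and Whitmore \cite{AHTWa,AHTWb,Hev}. These are preprints, and what we take from them is recorded in Theorem \ref{thm_LGC}.

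It remains to carry automorphy along $Z$. In \cite{NT21b} the image of $\rb$ is large compared with $n$, so the patched modules are finitely generated and have closed support. For us $\rb$ may have image $S_3$, and we have no bound for the ranks of the complexes at level $Q$. The arguments of \cite{Pan22,NT23,AHTWb} control these complexes in a formal neighbourhood of one point, which does not let us travel to a second point. We therefore patch an invariant of the complexes. If $y_1,\dots,y_c$ are null-homotopic on a complex with differential $D$, by homotopies $\lambda_i$, then
\[ \str(\lambda_1\cdots\lambda_c\,(dD)^c)\in\Omega^c/(y_1,\dots,y_c) \]
is a form of the localised Chern character (cf.\ \cite{ALJ}). It lies in a fixed compact module, however large the complex is. Its limit is thus a section of a coherent sheaf, and so has closed support. We show that this support contains $Z$, and that it misses every point at which the cohomology has bounded exponent.

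\textbf{Applications.} Our main result is the following.

\begin{introthm}\label{thm_ell}
Let $F$ be a CM field and let $E/F$ be an elliptic curve without complex multiplication such that $j(E)\in\cO_F$. Suppose that $G_{F(\zeta_{2^\infty})}\to\GL(E[2])$ is surjective. Then for each $n\geq1$ there is a regular algebraic cuspidal automorphic representation $\Pi$ of $\GL_{n+1}(\bA_F)$ such that, for every $\iota:\overline{\bQ}_p\cong\mathbf{C}$ and every finite place $v\nmid p$,
\[ \rec^T_{F_v}(\iota^{-1}\Pi_v)\cong\mathrm{WD}\big(\Sym^nH^1(E_{\overline F},\overline{\bQ}_p)|_{G_{F_v}}\big). \]
In particular, $L(\Sym^nE,s)$ is entire.
\end{introthm}

The hypotheses hold for all $j\in\cO_F$ outside a thin set. For an example take $F=\bQ(i)$ and $j=2+i$. The polynomial $(h+16)^3-jh$, whose roots classify the $2$-isogenies of $E$, is irreducible modulo $2-i$. The norm $1726^2+1$ of $j-1728$ is odd and not a square. So the theorem applies. The reduction of $E$ is supersingular at $2+i$ and ordinary at $2-i$, so none of its symmetric powers is polarizable.

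Theorem \ref{thm_ell} follows from a statement about Galois representations.

\begin{introthm}\label{thm_gal}
Let $F$ be a CM field and let $\rho:G_F\to\GL_2(\overline{\bQ}_2)$ be of Barsotti--Tate type and potentially unramified at every $v\nmid2$. Suppose that $\rb$ and $\rb|_{G_{F(\zeta_{2^\infty})}}$ both have projective image $S_3$. Then $\Sym^n\rho$ is automorphic for every $n\geq1$.
\end{introthm}

We prove this by joining $\rho$ to a Hilbert modular form through four congruences, alternately modulo $2$ and modulo $3$. The idea of a 2--3 switch, and of descending residual representations to a totally real field by Kummer theory, is due to Allen, Khare and Thorne \cite{AKT}. Their auxiliary elliptic curves acquire new places of multiplicative reduction, which Theorem \ref{thm_lift} does not allow. We use abelian surfaces with quaternionic multiplication, which have potentially good reduction everywhere.

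We do not treat curves with non-integral $j$-invariant. Our method would need results on changing the level, like those of \cite{Tho}, at Eisenstein maximal ideals and without self-duality.

\textbf{Notation.} CM fields are totally imaginary. We write $F^+$ for the maximal totally real subfield of $F$, $d_0=[F^+:\bQ]$, and $z\mapsto z^c$ for complex conjugation. Frobenius elements are geometric, and the cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. We write $\rec^T$ for the Tate-normalised local Langlands correspondence. We call $r:G_F\to\GL_n(\overline{\bQ}_p)$ \emph{automorphic} if it is the representation $r_\iota(\Pi)$ attached to a regular algebraic cuspidal $\Pi$. We let $L/\bQ_p$ be a large finite extension, with integers $\cO$, uniformizer $\varpi$ and residue field $k$. The symbol $\ad$ means the adjoint action on all matrices.

A \emph{soluble} extension is a tower of cyclic extensions. If $F'/F$ is a soluble CM extension and $r|_{G_{F'}}$ is irreducible, then $r$ is automorphic if and only if $r|_{G_{F'}}$ is \cite[Proposition 6.5.13]{ACC}. One can choose such an $F'$ to have arbitrarily large completions above finitely many places, and to be linearly disjoint from a given finite extension \cite[Lemma 4.1.2]{CHT}. We use these facts without comment.

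\section{Sequences of perfect complexes}

Let $M$ be a bounded complex of finite free modules, equipped with bases, and let $D$ be its differential. We write $dD$ for the matrix of $1$-forms obtained by differentiating the entries of $D$. We write $\str$ for the supertrace, which vanishes on graded commutators. The complex $\End(M)$ has differential $[D,-]$, and $dD$ is a cycle because $D^2=0$.

The next lemma belongs to the circle of ideas in \cite{ALJ}.

\begin{lemma}\label{lem_chern}
Let $R$ be the localisation of $L\llbracket z_1,\dots,z_m\rrbracket$ at a prime of height $c\geq1$, and let $\Omega^c=\bigwedge^c(\bigoplus_i R\,dz_i)$. Let $M$ be a bounded complex of finite free $R$-modules. Let $y_1,\dots,y_c$ be a system of parameters, and suppose that $y_i=[D,\lambda_i]$ in $\End(M)$. If $\sum_i(-1)^i\operatorname{length}H^i(M)\neq0$, then
\[ \tau=\str(\lambda_1\cdots\lambda_c(dD)^c)\notin(y_1,\dots,y_c)\Omega^c. \]
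\end{lemma}

\begin{proof}
Let $\check C$ be the complex $R\to\bigoplus_iR[1/y_i]\xi_i\to\cdots$ which computes local cohomology. Here the $\xi_i$ anticommute, and the differential is multiplication by $\sum\xi_i$. Since $\End(M)$ has cohomology of finite length, the projection $\End(M)\otimes\Omega^c\otimes\check C\to\End(M)\otimes\Omega^c$ is a quasi-isomorphism. Lift the class of $(dD)^c$ and apply $\str$. This gives a class $\mathrm{ch}(M)\in H^c_{\m_R}(\Omega^c)$. One lift is $\prod_i(1+\xi_i\lambda_i/y_i)\,(dD)^c$, so $\mathrm{ch}(M)$ is represented by $\pm\tau/y_1\cdots y_c$. It suffices to show that $\mathrm{ch}(M)\neq0$.

The class $\mathrm{ch}(M)$ does not depend on the $y_i$ or the $\lambda_i$. It does not depend on the bases, since a change of basis alters $dD$ by a boundary. It vanishes if $M$ is acyclic. It is additive in short exact sequences, as one sees by working with the endomorphisms which preserve the subcomplex. It therefore factors through the Grothendieck group of perfect complexes with cohomology of finite length.

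As $R$ is regular, the Euler characteristic identifies this group with $\bZ$. A generator is the Koszul complex on a regular system of parameters $u_1,\dots,u_c$. For this complex the formula gives $\pm c!\,du_1\wedge\dots\wedge du_c/u_1\cdots u_c$. This is non-zero, because in characteristic $0$ the $du_i$ are linearly independent modulo $\m_R$.
\end{proof}

Now let $P=\cO\llbracket z_1,\dots,z_m\rrbracket$, with maximal ideal $\m_P$. Suppose given, for each $N\geq1$, an ideal $I_N\subset\m_P^N$ and a bounded complex $K_N$ of finite free $P/I_N$-modules. We assume nothing about the ranks. By a \emph{point} we mean an $\cO$-algebra homomorphism $x:P\to\cO$ which kills every $I_N$. We set
\[ H^i_N(x)=H^i(K_N\otimes_{P,x}\cO/\varpi^N). \]

\begin{proposition}\label{prop_continuation}
Let $J\subset P$ be an ideal. Suppose that each element of $J$ has a power which is null-homotopic on $K_N/\m_P^N$ for all $N$. Let $x'$ be a point of $\Spec P/J$, and suppose that there are integers $a$, $b$ and $c\geq1$ with the following properties.
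\begin{enumerate}
\item For all $N$, $\varpi^bH^*_N(x')$ is generated by $b$ elements, and $\varpi^bH^i_N(x')=0$ if $i\notin[a,a+c]$.
\item The exponent of $H^*_N(x')$ tends to infinity with $N$.
\item The tangent space of $(P/J)[1/p]$ at $x'$ has dimension at most $m-c$.
\end{enumerate}
Then $x'$ lies on a unique irreducible component $Z$ of $\Spec P/J$. For every point $x$ of $Z$, the exponents of the groups $H^*_N(x)$ are unbounded.
\end{proposition}

\begin{proof}
\emph{The limit algebra.} Fix a non-principal ultrafilter on the positive integers. Write $K_N=V_N\otimes_\cO P/I_N$, where $V_N$ is a graded finite free $\cO$-module. Let $\cE$ be the graded algebra of sequences in $\End(V_N)\otimes P$, modulo those which tend $\m_P$-adically to $0$ along the ultrafilter. Define $\cE_0$ in the same way, with $\cO$ in place of $P$. Since $P$ is compact, the supertraces have a limit $\str:\cE\to P$. The differentials define $D\in\cE$ with $D^2=0$. Each element of $J$ has a power of the form $[D,\lambda]$ with $\lambda\in\cE$.

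For a point $x$, let $P_x=L\llbracket z-x\rrbracket$ be the completion of $P[1/p]$ at $x$. Taylor expansion gives a homomorphism
\[ \cE\to\cE_x=\cE_0[1/p]\llbracket z-x\rrbracket, \]
which is compatible with $d$ and with the supertrace $\cE_x\to P_x$.

\emph{Finite models.} Let $x$ be a point such that, for some $b$, every $\varpi^bH^*_N(x)$ is generated by $b$ elements. The complex $K_N\otimes_{P,x}\cO$ is a direct sum of shifts of $\cO$ and of complexes $[\varpi^j:\cO\to\cO]$. Let $e_N$ be the projector onto the summands which are shifts of $\cO$ or have $j>b$. It has rank at most $2b$ if $N>b$. The other summands have a contracting homotopy with denominator $\varpi^b$. In the limit we obtain an idempotent $e\in\cE_0$ and an element $h\in\cE_0[1/p]$ with $1-e=[D(x),h]$. Moreover $e\cE_0e=\End(W)$ for a graded finite free $\cO$-module $W$, with its usual supertrace.

The element $u=[D,h]\in\cE_x$ commutes with $D$ and is congruent to $1-e$ modulo $(z-x)$. By lifting of idempotents there is $w\in\cE_x$, a limit of polynomials in $u$, such that $uw=[D,hw]$ is an idempotent lifting $1-e$. It is conjugate to $1-e$ by some $g\in\cE_x$ of degree $0$ with $g\equiv1\bmod(z-x)$. Put $D'=gDg^{-1}$. Then $e$ commutes with $D'$, and $1-e$ is a boundary for $[D',-]$. Set
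\[ M_x=(W\otimes_\cO P_x,\ eD'e). \]
This is a bounded complex of finite free $P_x$-modules, and its cohomology is supported on $\Spec P_x/JP_x$. Its fibre at $x$ is obtained by taking the limit of the complexes $e_N(K_N\otimes_{P,x}\cO)$ and inverting $p$. Thus $H^i(M_x\otimes_{P_x}L)\neq0$ exactly when the exponent of $H^i_N(x)$ tends to infinity along the ultrafilter.

Suppose that $y_i=[D,\lambda_i]$ for $i=1,\dots,c$, with $y_i\in P$ and $\lambda_i\in\cE$. Put
\[ \tau=\str(\lambda_1\cdots\lambda_c(dD)^c)\in\Omega^c_P/(y_1,\dots,y_c), \qquad \Omega^c_P=\textstyle\bigwedge^c(\bigoplus_iP\,dz_i). \]
We claim that the image of $\tau$ over $P_x$ equals the same expression formed from $M_x$ and the homotopies $eg\lambda_ig^{-1}e$. Modulo the $y_i$, each of the $2c$ factors is a cycle. Since $\str$ kills boundaries, we may change any factor by a boundary. Now $g(dD)g^{-1}$ differs from $dD'$ by a boundary, and any cycle $f$ differs from $efe$ by a boundary. Finally $e(dD')e=d(eD'e)$, because $e$ is constant. This proves the claim.

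\emph{Conclusion.} By (1) and (2), the fibre of $M_{x'}$ has non-zero cohomology, lying in $c+1$ consecutive degrees. By \cite[Lemma 6.2]{CG}, the support of $H^*(M_{x'})$ has codimension at most $c$, and if equality holds then $H^*(M_{x'})$ lies in a single degree. By (3), equality does hold, $P_{x'}/JP_{x'}$ is regular of dimension $m-c$, and its spectrum is the support. In particular $Z$ is unique.

Choose $c$ elements of $J$ which generate $JP_{x'}$. Let $y_1,\dots,y_c$ be powers of them of the form $[D,\lambda_i]$, and form $\tau$. Apply Lemma \ref{lem_chern} to the localisation of $M_{x'}$ at the prime $JP_{x'}$. It shows that $\tau$ is non-zero at the generic point of $Z$. The support of $\tau$ is closed, so it contains any point $x$ of $Z$. By faithful flatness of completion, $\tau$ has non-zero image over $P_x$. If the exponents of the $H^*_N(x)$ were bounded, we could take $e=0$ in the construction of $M_x$, and this image would be zero.
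\end{proof}

\section{Taylor--Wiles places}\label{sec_TW}

In this section and the next we prove Theorem \ref{thm_lift}. Write $r=\Sym^{n-1}\rho$, $r'=\Sym^{n-1}\rho'=r_\iota(\Pi)$ and $F_\infty=F(\zeta_{p^\infty})$. We may assume that $\rho$ and $\rho'$ take values in $\GL_2(\cO)$, that they have the same reduction $\rb$, and that all eigenvalues of elements of their images lie in $\cO$.

The characters $\epsilon\det\rho$ and $\epsilon\det\rho'$ have finite order. After a soluble CM base change which does not change $H$, we may assume the following.
\begin{itemize}
\item We have $\zeta_{2p}\in F$, and $\Pi$ is Iwahori-spherical at every finite place.
\item Let $v$ be a place which divides $p$, or at which $\rho$ or $\rho'$ is ramified. Then $\rb$, $\epsilon\det\rho$ and $\epsilon\det\rho'$ are trivial on $G_{F_v}$. If $v\mid p$, then $\rho$ and $\rho'$ are crystalline at $v$, and are both ordinary or both non-ordinary. If $v\nmid p$, both are ramified extensions of $\epsilon^{-1}$ by $1$.
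\item The residue characteristic of each such place, and of each place where $\Pi$ is ramified, splits in an imaginary quadratic subfield of $F$.
\item For each $p$-adic place $\overline v$ of $F^+$ there is a second one $\overline v'$ such that the local degrees of the $p$-adic places other than $\overline v,\overline v'$ have sum greater than $d_0/2$.
\end{itemize}
The representation $\Pi$ has weight $0$, by \cite[Theorem 1.2.1]{AHTWa}. We are now in the situation of \cite[\S4]{AHTWb}. As there, we fix a finite set $S$ of finite places containing all those just mentioned, a neat level subgroup $U$ which is maximal outside $S$ and has $\Pi^U\neq0$, and a rational prime $\ell$ which splits in $F$ and is prime to $S$. We put $l_0=nd_0-1$.

For a $G_{F,S}$-module $V$ and $\sigma\in G_F$, evaluation of cocycles defines a map $H^1(G_{F,S},V)\to V/(\sigma-1)V$.

\begin{lemma}\label{lem_sigma}
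There are $\sigma_1,\dots,\sigma_q\in G_{F_\infty}$ with the following properties.
\begin{enumerate}
\item Each $\rb(\sigma_j)$ is non-scalar. Each of $r(\sigma_j)$ and $r'(\sigma_j)$ has $n$ distinct eigenvalues.
\item For $V=\ad r'(1)\otimes L$, the map $H^1(G_{F,S},V)\to\bigoplus_jV/(\sigma_j-1)V$ is injective.
\item For $V=k$ and $V=\ad\rb$, the kernel of this map is the image of the one-dimensional space $H^1(F_\infty/F,k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every open subgroup of $G_{F_\infty}$ has Zariski dense image in $\PGL_2$ under $\rho$ and under $\rho'$. So the elements satisfying (1) form a dense open subset $\Sigma$ of the set of $\sigma\in G_{F_\infty}$ with $\rb(\sigma)$ non-scalar. The cohomology groups are finite-dimensional. It is therefore enough to show that each class $\xi$ outside the claimed kernel is non-zero at some element of $\Sigma$.

If $V=k$, this holds because the $\sigma$ with $\rb(\sigma)$ non-scalar generate $G_{F_\infty}$.

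Let $V=\ad\rb$, and let $K/F_\infty$ be the extension cut out by $V$. Since $H^1(H,V)=0$, there is $\gamma\in G_K$ with $\xi(\gamma)\neq0$. If $\rb(\sigma)$ is non-scalar, then $(\sigma-1)V$ is the orthogonal complement of $k[\rb(\sigma)]$ for the trace form. These algebras span $V$, by irreducibility. So we can choose $\sigma$ with $\xi(\gamma)\notin(\sigma-1)V$. Then $\xi$ is non-zero at $\sigma$ or at $\gamma\sigma$, and hence at a nearby element of $\Sigma$.

Let $V=\ad r'(1)\otimes L$, and let $K/F_\infty$ be cut out by $\ad\rho'$. The projective image of $\rho'$ has semisimple Lie algebra. Hence $\Gal(K/F)$ has a central element which acts on $V$ by a scalar different from $1$, and $H^1(K/F,V)=0$. Thus $\xi(G_K)$ spans a non-zero subrepresentation of
\[ V=\textstyle\bigoplus_{i=0}^{n-1}(\Sym^{2i}\rho'\otimes(\det\rho')^{-i})(1)\otimes L. \]
Any $\sigma\in\Sigma$ acts semisimply, and has a non-zero fixed vector in each summand. As before, $\xi$ is non-zero at $\gamma\sigma$ for some $\gamma\in G_K$. This is an open condition on the set where $r'$ has distinct eigenvalues, so it holds at a nearby element of $\Sigma$.
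\end{proof}

Note that $\rb(\sigma_j)$ need not be semisimple. We need this freedom when $p=2$ and $H=S_3$.

By the Chebotarev density theorem, choose sets $Q_N=\{v_{1,N},\dots,v_{q,N}\}$ of places prime to $S$ and $\ell$, lying over distinct rational primes which split in $F$, such that $\Frob_{v_{j,N}}\to\sigma_j$ in $G_{F,S}$. We may assume that $q_v\equiv1\bmod p^N$ for $v\in Q_N$, and that each $\Frob_v$ satisfies Lemma \ref{lem_sigma}(1). We will often pass to a subsequence and renumber it.

Let $R_N$ be the pseudodeformation ring of the determinant of $\overline r$, for the group $G_{F,S\cup Q_N}$, with the condition of being semistable at $p$ with Hodge--Tate weights in a fixed large interval. This condition asks for a Cayley--Hamilton representation whose finite quotients are, at each $v\mid p$, subquotients of lattices in such semistable representations. The ring $R_N$ has a number of topological generators which is bounded independently of $N$. See \cite[\S2]{NT23} or \cite[\S3]{AHTWb}. Let $\mathfrak p_N\subset R_N$ be the prime given by $r'$.

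\begin{lemma}\label{lem_tangent}
There is a constant $C$ such that, for each $e\geq1$ and all large $N$,
\[ \operatorname{length}\Hom_\cO(\mathfrak p_N/\mathfrak p_N^2,\cO/\varpi^e)\leq e(nq-l_0)+C. \]
\end{lemma}

\begin{proof}
This is the computation of \cite[\S2]{NT23} and \cite[\S3]{AHTWb}, applied to our sets $Q_N$. It is shown there that the length differs by a bounded amount from that of the Selmer group in $H^1(G_{F,S\cup Q_N},\ad r'/\varpi^e)$ defined by the semistable condition at $p$. For large $N$, classes in the dual Selmer group are unramified outside $S$ and vanish at every $\sigma_j$. By Lemma \ref{lem_sigma}(2), this group has length bounded independently of $e$.

Now apply the Greenberg--Wiles formula. Since $r'$ is pure, it is generic at each place of $S$. Up to bounded errors, the global $H^0$ terms contribute $e$, the infinite places $-en^2d_0$, the $p$-adic places $en(n-1)d_0$, the other places of $S$ nothing, and the places of $Q_N$ contribute $enq$. The sum is $e(nq-l_0)$.
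\end{proof}

We next put $\rho$ and $\rho'$ in an irreducible family. For each $v\in S$ there is an $\cO$-flat, geometrically integral quotient $R_v$ of the lifting ring of $\rb|_{G_{F_v}}$ through which both $\rho$ and $\rho'$ factor.
\begin{itemize}
\item If $v\mid p$, take the ordinary or the non-ordinary component of the Barsotti--Tate lifting ring with determinant $\epsilon^{-1}$.
\item If $v\nmid p$ and $\rho$ is ramified at $v$, take the ring classifying extensions of $\epsilon^{-1}$ by $1$.
\item Otherwise take the unramified lifting ring.
\end{itemize}
For the irreducibility in the first two cases, see \cite[\S\S2.5--2.6]{Kis09a} and \cite[Proposition 2.3]{Gee06} when $p>2$, and \cite[\S\S2.3--2.5]{Kis09b} when $p=2$. The ring $R^{\mathrm{loc}}=\widehat{\bigotimes}_{v\in S}R_v$ is a domain \cite[Lemma 3.3]{BLGHT}.

\begin{proposition}\label{prop_family}
After passing to a subsequence, we can find a complete Noetherian local $\cO$-algebra $A$ which is a domain, homomorphisms $x,x':A\to\cO$, and representations $\rho_N:G_{F,S\cup Q_N}\to\GL_2(A/\m_A^N)$, with the following properties.
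\begin{enumerate}
\item $x\circ\rho_N$ and $x'\circ\rho_N$ are conjugate to $\rho$ and $\rho'$ modulo $\varpi^N$.
\item For $v\in S$, a conjugate of $\rho_N|_{G_{F_v}}$ factors through $R_v$.
\item For $v\in Q_N$, $\rho_N|_{G_{F_v}}$ has the same characteristic polynomials as a sum of characters $\chi_{v,1}\oplus\chi_{v,2}$. These characters become unramified after composition with $x$ or $x'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $R^\square_N$ be the $S$-framed deformation ring of $\rb$ for $G_{F,S\cup Q_N}$, with local conditions $R_v$ at $S$. We impose no condition at $Q_N$, and we do not fix the determinant globally. Fix $e\geq1$. We claim that, for $N$ large, the $R^{\mathrm{loc}}$-algebra $R_N^\square$ has the lifting property for small surjections $B\to B/I$ of Artinian local $R^{\mathrm{loc}}$-algebras with $\m_B^e=0$.

Let $v\in Q_N$. Since $q_v\equiv1\bmod p^e$, a lift of $\rb|_{G_{F_v}}$ to such a ring is a pair of commuting matrices, namely the images $\phi$ of Frobenius and of a generator of tame inertia. As $\phi$ is residually non-scalar, its centraliser is $B[\phi]$. So there is no local obstruction at $Q_N$.

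The global obstruction then lies in the relative cohomology group $H^2_S(\ad\rb)\otimes I$ of \cite[\S2]{CHT} and \cite[\S6.2]{ACC}. For $V=k$ or $\ad\rb$, the group $H^2_S(V)$ is dual to
\[ H^1_\perp(V)=\ker\big(H^1(G_{F,S},V)\to\textstyle\bigoplus_{v\in Q_N}H^1(F_v,V)\big). \]
By Lemma \ref{lem_sigma}(3), $H^1_\perp(k)$ has dimension $1$ and surjects onto $H^1_\perp(\ad\rb)$. Hence the trace $H^2_S(\ad\rb)\to H^2_S(k)$ is injective. It is therefore enough to lift the determinant, with its prescribed restrictions at $S$. After division by $\det\rho$, all the characters concerned are unramified at $S$.

Let $\mathcal C$ be the $p$-part of the ray class group of conductor $\prod_{v\in Q_N}v$. The Greenberg--Wiles formula gives
\[ \dim_{\bF_p}\Hom(\mathcal C/\langle\Frob_v:v\in S\rangle,\bF_p)=1+q-|S|-d_0. \]
So $\mathcal C$ has a generating family of size $q-d_0+1$ which includes the $\Frob_v$, $v\in S$. On the other hand, $\mathcal C$ contains the $p$-part of $(\prod_{v\in Q_N}k(v)^\times)/\cO_F^\times$. The group $\cO_F^\times$ has rank $d_0-1$, and for $N$ large its torsion maps to $p^e$-th powers. So $(\bZ/p^e)^{q-d_0+1}$ is a subquotient of $\mathcal C$. It follows that $\mathcal C/p^e$ is free over $\bZ/p^e$, and that the $\Frob_v$ ($v\in S$) are part of a basis. The required character exists, and the claim follows.

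The relative tangent spaces have bounded dimension, which we may assume is a constant $g_0$. Put $A_0=R^{\mathrm{loc}}\llbracket Y_1,\dots,Y_{g_0}\rrbracket$. By the claim, after passing to a subsequence we have isomorphisms $R_N^\square/\m^N\cong A_0/\m_{A_0}^N$. These give the $\rho_N$. By compactness, we may assume that the points of $A_0$ defined by $\rho$ and $\rho'$ agree modulo $\varpi^N$ with fixed points $x$ and $x'$. We may also assume that the characteristic polynomial of $\rho_N(\Frob_{v_{j,N}})$ is the reduction of a fixed monic $f_j\in A_0[T]$.

Let $A$ be the quotient of $A_0[T_1,\dots,T_q]/(f_j(T_j))_j$ by a minimal prime. It is a finite extension of the domain $A_0$, so $x$ and $x'$ extend to it. The extensions take values in $\cO$, which contains all the eigenvalues. Finally, for $v=v_{j,N}$ the group $\rho_N(G_{F_v})$ lies in the algebra generated by $\rho_N(\Frob_v)$, which is $(A/\m_A^N)[T]/(f_j)$. The two roots of $f_j$ define $\chi_{v,1}$ and $\chi_{v,2}$.
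\end{proof}

\section{Proof of the lifting theorem}

We keep the notation of \S\ref{sec_TW}. Let $X_U$ be the locally symmetric space of $\GL_{n,F}$ of level $U$, and let $\bT^S$ be the unramified Hecke algebra over $\cO$. A representation of $G_{F,S}$ of dimension $n$ determines a system of eigenvalues of $\bT^S$. Let $\m$ denote the maximal ideal given by $\overline r$, in $\bT^S$ or in $\bT^{S\cup Q_N}$.

Let $U_0(N)\subset U$ be the subgroup of Iwahori level at $Q_N$. Let $\Delta_N=\prod_{v\in Q_N}k(v)^\times(p)^n$ be the maximal $p$-power quotient of the product of the diagonal tori over the $k(v)$. Let $U_1(N)$ be the kernel of $U_0(N)\to\Delta_N$. For $v\in Q_N$ and $1\leq i\leq n$ there are commuting characters $t_{v,i}$ of $F_v^\times$, with values in the Hecke algebra of level $U_1(N)$, which restrict on units to the diamond operators \cite[\S2.2]{ACC}. We view them as characters of the Weil group $W_{F_v}$. Let $\bT_N$ be the algebra of endomorphisms of $H^*(X_{U_1(N)},\cO)_\m$ generated by $\bT^{S\cup Q_N}$ and the values of the $t_{v,i}$.

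The following is a weak form of the local-global compatibility theorem used in \cite[\S4]{AHTWb}. That theorem combines \cite{AHTWa}, at $p$, with \cite{Hev}, at the Taylor--Wiles places. It has no hypothesis on $\overline r$.

\begin{theorem}[A'Campo--Hevesi--Thorne--Whitmore]\label{thm_LGC}
There are an integer $e_0$ and an operator $\delta\in\bT^S$, with non-zero eigenvalue on $\Pi$, such that the following holds for every $N$. There are an ideal $\mathcal I_N\subset\bT_N$ with $(\delta\mathcal I_N)^{e_0}=0$ and a homomorphism of $\bT^{S\cup Q_N}$-algebras $R_N\to\bT_N/\mathcal I_N$. For $v\in Q_N$, this homomorphism takes the characteristic polynomial of $\sigma\in W_{F_v}$ to $\prod_i(T-t_{v,i}(\sigma))$.
\end{theorem}

Here $\delta$ is a Hecke operator at $\ell$. Its eigenvalue is non-zero provided that $r'\oplus(r')^{c,\vee}\epsilon^{1-2n}$ is generic at the places above $\ell$. This holds for us, because the two summands are pure of weights $n-1$ and $3n-1$, and $n\geq2$.

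We also need a consequence of Franke's theorem (see the proof of \cite[Theorem 2.4.10]{ACC}). Suppose that the eigenvalues attached to an absolutely irreducible representation occur in $H^i(X_U,L)$. Then that representation is automorphic and $i\in[q_0,q_0+l_0]$, where $q_0=d_0n(n-1)/2$.

Suppose, for a contradiction, that $r$ is not automorphic. We can then choose $f,f'\in\bT^S$ with the following properties, valid for all $N$.
\begin{itemize}
\item $f$ kills $H^*(X_U,\cO/\varpi^N)$, and is non-zero at $r$.
\item $f'$ kills $H^i(X_U,\cO/\varpi^N)$ for $i\notin[q_0,q_0+l_0]$, and is non-zero at $r'$.
\end{itemize}
Indeed, choose operators with these properties for $L$-coefficients, multiply them by a power of $p$ which kills the torsion in $H^*(X_U,\cO)$, and square them.

\textbf{The complexes.} Choose $nq$ generators $1+s_i$ of $\Delta_N$. Choose also a list $X_1,\dots,X_g$ of Hecke operators, with $g$ independent of $N$, made up of:
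\begin{itemize}
\item elements of $\m\subset\bT^{S\cup Q_N}$ which topologically generate $R_N$;
\item the operators $\delta$, $f$, $f'$, each minus a constant so that it lies in $\m$;
\item the operators $t_{v,i}(\Frob_v)$, each minus a constant which is independent of $N$ and lifts the reduction of $\chi_{v,1}^{n-i}\chi_{v,2}^{i-1}(\Frob_v)$.
\end{itemize}
This is possible after passing to a subsequence. Let $P=\cO\llbracket s,X\rrbracket$, a power series ring in $m=nq+g$ variables. Then $\cO[\Delta_N]\llbracket X\rrbracket=P/I_N$ with $I_N\subset\m_P^N$.

The complex $C_N=R\Gamma(X_{U_1(N)},\cO)_\m$ is naturally an object of the derived category of modules over the abstract Hecke algebra \cite[\S2]{NT16}, and hence over $\cO[\Delta_N][X]$. It is perfect over $\cO[\Delta_N]$. By the Koszul resolution of the diagonal, it is also perfect over $\cO[\Delta_N][X]$. Let $K_N$ be a bounded complex of finite free modules which represents $C_N\otimes_{\cO[\Delta_N][X]}P/I_N$. Its cohomology is a direct summand of $H^*(C_N)$.

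Let $P_N$ be the ring obtained from $R_N[\Delta_N]$ by adjoining formal variables for the operators of the third kind, and imposing the relations at $Q_N$ which appear in Theorem \ref{thm_LGC}. Then $P_N=P/J_N$ for some ideal $J_N$. After passing to a subsequence, there is an ideal $J\subset P$ with $J+\m_P^N=J_N+\m_P^N$ for all $N$.

If $y\in J_N$, then $(\delta y)^{e_0}$ kills $H^*(K_N)$. This cohomology lies in degrees $[0,\dim X_U]$, so $(\delta y)^{e_0(\dim X_U+1)}$ is null-homotopic on $K_N$. Thus the ideal $\delta J$ satisfies the first assumption of Proposition \ref{prop_continuation}.

\textbf{The two points.} The representation $\Sym^{n-1}\rho_N$ and the characters $\chi_{v,1}^{n-i}\chi_{v,2}^{i-1}$ define a homomorphism $P_N\to A/\m_A^N$. The semistability condition holds because each Artinian quotient of $R_v$ ($v\mid p$) is a quotient of a reduced finite flat $\cO$-algebra quotient of $R_v$. After passing to a subsequence, these homomorphisms are the reductions of a single map $P/J\to A$. Composing it with $x$ and $x'$ gives two points of $P/J$, which we again call $x$ and $x'$. They satisfy $s=0$. Since $A$ is a domain, they lie in a common irreducible subset of $\Spec P/\delta J$.

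Let $\mathfrak d\in\cO[X]$ be the polynomial which represents
\[ \prod_{v\in Q_N}\prod_{i\neq j}\big(t_{v,i}(\Frob_v)-t_{v,j}(\Frob_v)\big). \]
By Lemma \ref{lem_sigma}(1), it is non-zero at $x$ and at $x'$. The next lemma is of the kind used in \cite[\S3]{NT23}.

\begin{lemma}\label{lem_old}
The endomorphism $\mathfrak d$ of $H^i(X_{U_0(N)},\cO/\varpi^N)$ factors, $\bT^{S\cup Q_N}$-linearly, through a direct sum of copies of $H^i(X_U,\cO/\varpi^N)$. The number of copies is independent of $N$.
\end{lemma}

\begin{proof}
Since $q_v\equiv1\bmod\varpi^N$, the Iwahori--Hecke algebra at $Q_N$ over $\cO/\varpi^N$ is the group algebra of $(\bZ^n\rtimes S_n)^q$. The operators $t_{v,i}=t_{v,i}(\Frob_v)$ form the standard basis of the lattice. Corestriction to level $U$, followed by restriction, is the operator $\sum_{w\in S_n^q}w$. Write
\[ \prod_v\prod_{i\neq j}(t_{v,i}\otimes1-1\otimes t_{v,j})=\sum_h a_h\otimes b_h. \]
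Then $\sum_ha_h\,w(b_h)$ equals $\mathfrak d$ if $w=1$, and equals $0$ otherwise. Therefore $\mathfrak d=\sum_ha_h\circ\mathrm{res}\circ\mathrm{cores}\circ b_h$.
\end{proof}

We have $C_N\otimes^{\mathbf L}_{\cO[\Delta_N]}\cO\cong R\Gamma(X_{U_0(N)},\cO)_\m$. So for $z\in\{x,x'\}$ there is a spectral sequence which converges to $H^*_N(z)$. It starts from the Koszul complexes, placed in degrees $[-g,0]$, of the operators $X_j-z(X_j)$ on the groups $H^i(X_{U_0(N)},\cO/\varpi^N)_\m$. A polynomial in $X$ acts on the Koszul cohomology by its value at $z$.

We now verify conditions (1)--(3) of Proposition \ref{prop_continuation} for $\delta J$ and $x'$, with $a=q_0-g$ and $c=g+l_0$.

(1) By Lemma \ref{lem_old}, multiplication by $\mathfrak d(x')$ takes each Koszul cohomology group to a module with a bounded number of generators. Moreover $(\mathfrak df')(x')$ kills those with $i\notin[q_0,q_0+l_0]$. The spectral sequence has a bounded number of terms, so (1) follows.

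(2) The representation $\Pi$ contributes to $H^*(X_{U_0(N)},L)$ with every ordering of the eigenvalues of $r'(\Frob_v)$, $v\in Q_N$. One ordering gives a point $x'_N$ of $P$ such that $x'_N\to x'$. We may assume that $x'_N\equiv x'\bmod\varpi^N$. The complex $K_N\otimes_{P,x'_N}L$ is not acyclic, so $K_N\otimes_{P,x'_N}\cO$ has a shift of $\cO$ as a direct summand. Hence $H^*_N(x')$ contains $\cO/\varpi^N$.

(3) We may replace $\delta J$ by $J$, as $\delta(x')\neq0$. At $x'$ the values of the $t_{v,i}$ on any Frobenius lift are simple roots of its characteristic polynomial. So a tangent vector is determined by its values on the variables which generate $R_N$. Apply Lemma \ref{lem_tangent} and let $e\to\infty$. The tangent space has dimension at most $nq-l_0=m-c$.

By Proposition \ref{prop_continuation}, $x'$ lies on a unique component $Z$. This component must contain $x$, so the exponents of the $H^*_N(x)$ are unbounded. But by Lemma \ref{lem_old} and the spectral sequence, these groups are all killed by a fixed power of $(\mathfrak df)(x)\neq0$. This contradiction proves Theorem \ref{thm_lift}. \qed

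\section{Two Shimura curves}

Let $\mathfrak D\in\{6,15\}$, and let $B$ be the quaternion algebra over $\bQ$ of discriminant $\mathfrak D$. Fix a maximal order $\cO_B$. For a prime $l$, let $\mathcal K_l\subset B_l^\times/\bQ_l^\times$ be the normaliser of $\cO_B\otimes\bZ_l$. Let $X_{\mathfrak D}/\bQ$ be the Shimura curve of $B^\times/\mathbf G_m$ of level $\prod_l\mathcal K_l$, with its elliptic points removed. It is an open subset of the full Atkin--Lehner quotient. The Shimura tower is an \'etale $\prod_l\mathcal K_l$-torsor over $X_{\mathfrak D}$, defined over $\bQ$. So a point $t\in X_{\mathfrak D}(F)$ gives homomorphisms
\[ r_{t,l}:G_F\to\mathcal K_l\subset\PGL_2(\overline{\bQ}_l). \]

Only finitely many points of $X_{\mathfrak D}(F)$ are CM points, and we always exclude them. A point $t$ gives an abelian surface $\mathcal A_t/\overline F$ with an action of $\cO_B$, which is equivariantly isogenous to its Galois conjugates \cite{GQ09}. By the theorem of Ribet and Pyle, in the form given in \cite{Gui12}, there is an abelian variety of $\GL_2$-type over $F$ which is geometrically isogenous to a power of $\mathcal A_t$. Its $H^1$ gives a compatible system of representations $\rho_{t,l}:G_F\to\GL_2(\overline{\bQ}_l)$. It has the following properties.
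\begin{itemize}
\item Each $\rho_{t,l}$ is pure and of Barsotti--Tate type. It is potentially unramified away from $l$, since $\mathcal A_t$ has potentially good reduction everywhere.
\item $\rho_{t,l}$ is potentially ordinary at $v\mid l$ exactly when $\mathcal A_t$ has ordinary reduction there. This never happens if $l\mid\mathfrak D$.
\item The projectivisation of $\rho_{t,l}$ is $r_{t,l}$. Indeed, the two agree on an open normal subgroup, and the image of that subgroup has trivial centraliser.
\end{itemize}

The semisimplified reduction of $\mathcal K_l\subset\PGL_2(\overline{\bQ}_l)$ has image $\PGL_2(\bF_l)$ if $l\nmid\mathfrak D$. If $l\mid\mathfrak D$, it has image $(\bF_{l^2}^\times/\bF_l^\times)\rtimes\bZ/2$. So for both values of $\mathfrak D$ we obtain an $S_3$-torsor at $l=2$, and a $\mathcal D$-torsor at $l=3$, where $\mathcal D$ is the dihedral group of order $8$. We write
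\[ \overline r_{t,2}:G_F\to S_3,\qquad\overline r_{t,3}:G_F\to\mathcal D \]
for their fibres. The reduced norm identifies $\mathcal D^{\mathrm{ab}}$ with $\bQ_3^\times/(\bQ_3^\times)^2$. Let $\eta:\mathcal D\to\{\pm1\}$ be the parity of the valuation, whose kernel is cyclic of order $4$. Let $\omega:\mathcal D\to\{\pm1\}$ be the non-trivial character which kills the class of $3$.

\begin{lemma}\label{lem_covers}
\begin{enumerate}
\item The following torsors are geometrically connected curves of genus $0$: the $S_3$-torsor over $X_{15}$; the $\mathcal D$-torsor over $X_6$; and the $S_3\times\{\pm1\}$-torsor over $X_6$ whose second factor is given by $\eta$.
\item The $S_3\times\mathcal D$-torsor over $X_{15}$ is geometrically connected.
\item There is a character $\chi_0:G_\bQ\to\{\pm1\}$ such that $\omega\circ\overline r_{t,3}=\chi_0\cdot(\operatorname{sgn}\circ\overline r_{t,2})$ for all points $t$ of $X_6$.
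\end{enumerate}
\end{lemma}

\begin{proof}
The two Atkin--Lehner quotients have genus $0$. Their elliptic points have orders $(2,4,6)$ and $(6,2,2,2)$ respectively \cite[\S\S3, 5]{Elk98}. They are the CM points of the discriminants listed below. Loops around them generate the geometric fundamental groups.
\[
\begin{array}{c|c|c|c|c|c}
\mathfrak D&\text{discriminant}&\text{monodromy}&\text{norm}&\text{order in }S_3&\text{order in }\mathcal D\\\hline
6&-24&\sqrt{-6}&6&2&2\\
6&-4&1+\sqrt{-1}&2&2&4\\
6&-3&(3+\sqrt{-3})/2&3&3&2\\\hline
15&-3&(3+\sqrt{-3})/2&3&3&2\\
15&-12&\sqrt{-3}&3&2&2\\
15&-15&\sqrt{-15}&15&1&2\\
15&-60&\sqrt{-15}&15&2&2
\end{array}
\]
To compute the last two columns, note that at $l\mid\mathfrak D$ an element whose norm has odd valuation maps to a reflection, while a unit maps to its class in $\bF_{l^2}^\times/\bF_l^\times$. For $\mathfrak D=15$ and $l=2$, an element $\sqrt{-e}$ is trivial modulo $2$ exactly when $(1+\sqrt{-e})/2\in\cO_B$.

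The table shows that the torsors in (1) are geometrically connected. They have degrees $6$, $8$, $12$ and ramification indices $(3,2,2)$, $(2,4,2)$, $(2,2,6)$. Each has genus $0$, by the Riemann--Hurwitz formula.

For (2), the norms $3$ and $15$ generate $\mathcal D^{\mathrm{ab}}$, so the geometric fundamental group surjects onto $\mathcal D$. By Goursat's lemma it suffices to check that $\operatorname{sgn}$ does not factor through $\mathcal D$. But it takes different values on the two loops of norm $3$.

For (3), the characters $\omega$ and $\operatorname{sgn}$ agree on all three loops.
\end{proof}

Let $Y\to X_{\mathfrak D}$ be one of the torsors in Lemma \ref{lem_covers}(1), with group $G$, and let $\varphi:G_F\to G$ be a homomorphism. The $F$-points of the twist $Y_\varphi$ map to points $t\in X_{\mathfrak D}(F)$ at which the fibre of $Y$ is given by $\varphi$. The curve $Y_\varphi$ is an open subset of a conic. After a soluble CM extension with large enough completions, it becomes an open subset of $\mathbf P^1$. This extension can be taken linearly disjoint from any given finite extension. We may then use weak approximation and Hilbert irreducibility on $Y_\varphi$.

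\section{Application to symmetric power functoriality}

Call a representation of Barsotti--Tate type \emph{good} if all of its symmetric powers are automorphic. This property is unchanged by a twist of finite order, by soluble CM base change, and by passing to another member of a compatible system. In particular, when we apply Theorem \ref{thm_lift} it is enough to match the projective residual representations.

Call a character $G_F\to\{\pm1\}$ \emph{non-CM} if the field it cuts out is not CM. Such a character remains non-CM, and so non-trivial, over every CM extension of $F$. It also remains non-CM after multiplication by a character of $G_\bQ$ of order at most $2$. Any $\psi$ with $\psi\neq\psi^c$ is non-CM.

\begin{proposition}\label{prop_descent}
Let $F$ be a CM field containing $\sqrt{-1}$, let $t\in X_6(F)$, and put $\varphi=\overline r_{t,3}$. Suppose that $\psi=\omega\circ\varphi$ is non-CM. Suppose that $\eta\circ\varphi$ cuts out $F(\sqrt d)$ for a positive integer $d$, and that it is not in the group generated by $\psi$, $\psi^c$ and the mod $3$ cyclotomic character. Then $\rho_{t,3}$ is good.
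\end{proposition}

\begin{proof}
Let $T^\pm$ be the torus $x^2\mp dy^2=1$ over $\bQ$. Over $F$ we identify the two tori using $\sqrt{-1}$, and call them $T$. If $F'/F$ is a CM extension, then
\[ T^\pm((F')^+)=\{z\in T(F'):z^c=z^{\pm1}\}. \]
Write $\mathcal D=\bZ/4\rtimes\langle s\rangle$, where $\omega(s)=1$. Then $\varphi$ is given by a class $\xi\in H^1(F,T[4])$. Its image in $H^1(F,T)\subset\operatorname{Br}(F)$ is killed by a soluble CM base change, which we can choose so as to preserve the hypotheses. So we may assume that $\xi$ is the Kummer class of some $u\in T(F)$.

By the Chebotarev density theorem, choose an odd place $v_0$ of $F^+$ which splits in $F(\zeta_3)$, such that at both places $v,v^c$ of $F$ above it $\varphi$ is unramified, $\eta\varphi(\Frob)=-1$ and $\psi(\Frob)=1$. At these places $\varphi(\Frob)$ is conjugate to $s$. So $\xi$ is trivial there, and $u$ is locally a fourth power. By weak approximation, we can change $u$ by a fourth power so that it is close to $1$ at $v$ and $v^c$. Then $u/u^c\in T^-(F^+)$ has an eighth root $z\in T^-(F^+_{v_0})$.

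The field $F_1^+=F^+(z)$ is totally real, because $T^-(\bR)$ is a circle. It is obtained by adjoining $z^4$, $z^2$ and $z$ in turn, and each step has degree at most $2$. So $F_1=FF_1^+$ is a soluble CM extension of $F$. The field $F_1(\zeta_3)$ embeds in $F^+_{v_0}$, so it does not contain $\sqrt d$. The other two non-trivial characters of $\mathcal D$ pull back to non-CM characters. Hence $\varphi(G_{F_1(\zeta_3)})=\mathcal D$.

The element $u_1=u/z^4$ is fixed by $c$, so it lies in $T^+(F_1^+)$. Its Kummer class restricts to $\xi$ over $F_1$. The Galois group acts on $T^+[4]$ by the quadratic character of $\bQ(\sqrt{-d})$. We thus obtain a homomorphism $\varphi^+:G_{F_1^+}\to\mathcal D$ which extends $\varphi|_{G_{F_1}}$, and such that $\eta\circ\varphi^+$ cuts out the CM field $M=F_1^+(\sqrt{-d})$.

Lift $\varphi^+$ to $\overline\sigma:G_{F_1^+}\to\GL_2(\overline{\bF}_3)$. It is induced from $G_M$, so it is totally odd and modular. It is irreducible on $G_{F_1^+(\zeta_3)}$. Make a further soluble totally real base change which preserves these properties and the projective image. We can arrange that $\overline\sigma$ is unramified away from $3$, and that at each $v\mid3$ it is trivial and has a non-ordinary Barsotti--Tate lift, coming from a supersingular elliptic curve. Choose a place $w\nmid3$ which is inert in $M$ and has $q_w\equiv1\bmod3$. As $\overline\sigma(\Frob_w)$ has distinct eigenvalues, there is a local lift at $w$ which is a sum of two characters with ramified ratio, of inertial type $\theta\oplus\theta^{-1}$ for a character $\theta$ of order $3$.

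Now apply the theorem of Gee and of Barnet-Lamb, Gee and Geraghty on modular lifts with prescribed types and prescribed ordinarity \cite[Th\'eor\`eme 3.2.2]{BD14}. It gives a Hilbert modular form of parallel weight $2$ whose Galois representation $\sigma$ lifts $\overline\sigma$, is Barsotti--Tate and not potentially ordinary at each $v\mid3$, has the above type at $w$, and is unramified elsewhere.

This form does not have CM. Indeed, the only possible CM field is $M$, and $\sigma|_{G_{F^+_{1,w}}}$ is not isomorphic to its unramified quadratic twist. By \cite{NT26} and base change, $\sigma|_{G_{F_1}}$ is good. It is also pure \cite{Bla06}. Theorem \ref{thm_lift}, with $p=3$, shows that $\rho_{t,3}$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_gal}]
We may assume that $\sqrt{-1}\in F$. We construct three points in turn, replacing $F$ by a soluble CM extension at each step.

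\emph{Step 1.} Let $\varphi:G_F\to S_3$ be the projectivisation of $\rb$, and let $Y$ be the $S_3$-torsor over $X_{15}$. For $v\mid2$, the points of $Y_\varphi(\overline F_v)$ with ordinary reduction form an open set, and so do those with supersingular reduction. Both sets are non-empty, as one sees near the CM points of discriminants $-15$ and $-3$. After a base change which preserves the hypotheses, $Y_\varphi$ is rational and both sets contain $F_v$-points for every $v\mid2$.

By Lemma \ref{lem_covers}(2), the $\mathcal D$-torsor over $Y_\varphi$ is geometrically connected. By the Weil bounds, for almost every $v$ each conjugacy class of $\mathcal D$ occurs as the Frobenius of the fibre over a non-empty open subset of $Y_\varphi(F_v)$. Choose four such places $v_1,v_1^c,v_2,v_2^c$, all distinct. By weak approximation we find $t_1\in X_{15}(F)$ with the following properties.
\begin{itemize}
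\item $\overline r_{t_1,2}=\varphi$.
\item $\rho_{t_1,2}$ and $\rho$ are potentially ordinary at the same places above $2$.
\item Under $\overline r_{t_1,3}$, the Frobenius elements at $v_1,v_2$ generate $\mathcal D^{\mathrm{ab}}$, and those at $v_1^c,v_2^c$ are trivial.
\end{itemize}
By Theorem \ref{thm_lift} with $p=2$, it suffices to show that $\rho_{t_1,2}$ is good, or equivalently that $\rho_{t_1,3}$ is good. The three non-trivial characters of $\mathcal D$ pull back under $\overline r_{t_1,3}$ to non-CM characters. So $\overline r_{t_1,3}$ is surjective over every CM extension of $F$.

\emph{Step 2.} Twist the $\mathcal D$-torsor over $X_6$ by $\overline r_{t_1,3}$. Since $3\nmid|\mathcal D|$, the geometric monodromy of the $S_3$-torsor over this twist contains $A_3$. By Hilbert irreducibility we find $t_2\in X_6(F)$ such that $\overline r_{t_2,3}=\overline r_{t_1,3}$ and the image of $\overline r_{t_2,2}$ contains $A_3$. Neither $\rho_{t_1,3}$ nor $\rho_{t_2,3}$ is potentially ordinary at any place above $3$. By Theorem \ref{thm_lift} with $p=3$, it suffices to show that $\rho_{t_2,3}$, or equivalently $\rho_{t_2,2}$, is good.

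The character $\psi=\omega\circ\overline r_{t_2,3}$ is non-CM. By Lemma \ref{lem_covers}(3), so is $\operatorname{sgn}\circ\overline r_{t_2,2}$. Hence $\overline r_{t_2,2}$ is surjective over every CM extension of $F$.

\emph{Step 3.} Choose an integer $d>0$ such that the character $\eta_d$ of $F(\sqrt d)/F$ is not in the group generated by $\psi$, $\psi^c$ and the mod $3$ cyclotomic character. Twist the $S_3\times\{\pm1\}$-torsor over $X_6$ by $(\overline r_{t_2,2},\eta_d)$. After a base change which preserves the condition on $d$, we find $t_3\in X_6(F)$ with
\[ \overline r_{t_3,2}=\overline r_{t_2,2},\qquad\eta\circ\overline r_{t_3,3}=\eta_d. \]
Neither $\rho_{t_2,2}$ nor $\rho_{t_3,2}$ is potentially ordinary at any place above $2$. By Theorem \ref{thm_lift} with $p=2$, it suffices to show that $\rho_{t_3,2}$, or equivalently $\rho_{t_3,3}$, is good. Lemma \ref{lem_covers}(3) gives $\omega\circ\overline r_{t_3,3}=\psi$, so this follows from Proposition \ref{prop_descent}.
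\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ell}]
The curve $E$ has potentially good reduction everywhere. By Serre's open image theorem, Theorem \ref{thm_gal} applies to $H^1(E_{\overline F},\overline{\bQ}_2)$. This gives $\Pi$. By the Chebotarev density theorem, $r_\iota(\Pi)\cong\Sym^nH^1(E_{\overline F},\overline{\bQ}_p)$ for all $p$ and $\iota$.

By \cite{Var24}, the two Weil--Deligne representations in the statement have the same semisimplification. Their Frobenius eigenvalues all have the same absolute value, so both monodromy operators vanish. Both are Frobenius-semisimple, so they are isomorphic. Thus $L(\Sym^nE,s)=L(\Pi,s-n/2)$, which is entire because $\Pi$ is cuspidal.
\end{proof}

\end{document}
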